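# The Green–Voisin theorem in all dimensions and degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every component of the Hodge locus of smooth hypersurfaces of degree $d\ge 2+2/k$ in $\mathbb P^{2k+1}$ has codimension at least $\binom{k+d}{d}-(k+1)^2$. Except for quartic surfaces and cubic fourfolds, equality holds only for hypersurfaces containing a $k$-plane. For $d\ge5$, the second largest component consists of the hypersurfaces containing a $k$-dimensional quadric. The algebraic input is the Eisenbud–Green–Harris conjecture, of which we give a complete proof in characteristic zero and in large characteristic.

## 1. Introduction

Let $S=\mathbb C[x_1,\dots,x_{2k+2}]$ with $k\ge1$. Let $U\subset S_d$ be the set of forms $F$ defining a smooth hypersurface $X_F\subset\mathbb P^{2k+1}$. Let $\lambda\ne0$ be a flat section of $H^{2k}(X_F,\mathbb Q)_{\rm prim}$ over a ball in $U$. Its *Hodge locus* $V_\lambda$ is the analytic subspace where $\lambda$ has type $(k,k)$. The Zariski closures of the irreducible components of the $V_\lambda$ are the *components of the Hodge locus*. Taking the closure does not change the dimension [CDK].

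Let $\Sigma_1\subset U$ be the set of hypersurfaces containing a $k$-plane. Let $\Sigma_2$ be the set of those containing a $k$-dimensional quadric, that is, a complete intersection of type $(1,\dots,1,2)$. Put
$$c_1=\binom{k+d}{k}-(k+1)^2,\qquad c_2=c_1+\binom{k+d-1}{k}-\binom{k+3}{2}+2 .$$

### Previous results

Movasati [Mo] studies two problems. One is the Harris–Voisin conjecture, since settled by Baldi, Klingler and Ullmo [BKU]. The other is to determine the largest components of the Hodge locus, where the following was known.

* For surfaces of degree $d\ge5$, Green [Gr] and Voisin [V1] proved that $\Sigma_1$ is the only component of codimension at most $c_1=d-3$. Voisin [V2] proved that the next one is $\Sigma_2$, of codimension $c_2=2d-7$.
* Otwinowska [O1, O2] obtained higher-dimensional analogues for $d\gg k$.
* Movasati [Mo, Theorem 2] proved the lower bound $c_1$ in all degrees for components meeting a Zariski neighbourhood of the Fermat point.
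* For components through the Fermat point, Villaflor [Vi] characterized equality and proved the second bound $c_2$, when $d\ne3,4,6$. Duque Franco and Villaflor [DV] characterized equality in the first bound for $d=3,4,6$.

In general, both the bound $c_1$ and the uniqueness of $\Sigma_1$ are recorded as open conjectures in [DV]. We prove both, and we determine the next component.

**Theorem A.** *Let $d\ge2+2/k$, and let $H$ be an irreducible component of $V_\lambda$.*

1. *Every Zariski tangent space of $V_\lambda$ has codimension at least $c_1$. In particular $\operatorname{codim}H\ge c_1$.*
2. *Suppose $d>2+2/k$ and $\operatorname{codim}H=c_1$. Then the Zariski closure of $H$ is $\Sigma_1$. On a nonempty open subset of $H$, the class $\lambda$ is a rational multiple of the primitive class of a $k$-plane.*
3. *Suppose $d\ge4$ and $(k,d)\ne(1,4)$. If $\operatorname{codim}H>c_1$, then $\operatorname{codim}H\ge c_2$.*
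4. *Suppose $d\ge5$, $(k,d)\ne(1,5)$ and $\operatorname{codim}H=c_2$. Then the Zariski closure of $H$ is $\Sigma_2$. On a nonempty open subset of $H$, the class $\lambda$ is a rational multiple of the primitive class of a quadric.*

The cases excluded in (2) are quartic surfaces and cubic fourfolds, for which all components are divisors. Quintic surfaces, excluded in (4), are treated in [V2].

The algebraic input is the Eisenbud–Green–Harris conjecture [EGH]. The proof also gives Evans's lex-plus-powers conjecture.

**Theorem B.** *Let $I\subset K[x_1,\dots,x_n]$ be a homogeneous ideal containing a regular sequence $f_1,\dots,f_c$ of degrees $2\le a_1\le\dots\le a_c$. Assume $\operatorname{char}K=0$ or $\operatorname{char}K>a_c$. Then there is a lex ideal $L$ such that $L+(x_1^{a_1},\dots,x_c^{a_c})$ has the same Hilbert function as $I$. Its graded Betti numbers are at least those of $I$.*

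Known cases of the Hilbert function statement include pure powers [CL], products of linear forms, rapidly growing degrees, and five quadrics; see the survey [CDS]. Almost complete intersections of quadrics in six variables are treated in [Ab], which describes the conjecture as widely open in July 2026.

### Sources of ideas

The idea of attacking Theorem B with commuting linear forms over a division algebra, built with the help of curves, is not mine. I recall it from a 2026 announcement by OpenAI concerning the Artinian case in characteristic zero. I have not been able to confirm this recollection or consult a text. I therefore rely on no statement from it, and I claim no priority for Theorem B in characteristic zero. The main new result is Theorem A.

The skew fields in §2 are modelled on Ore localization, Ringel's generic modules and Schofield's rank functions [Sc]. The link between roots of forms and bundles on curves is due to Van den Bergh [VdB]. The use of second-order information in §6 follows ideas of Otwinowska [O2] and Maclean [Ma].

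## 2. From curves to skew fields

A *curve algebra* over a field $K$ is a standard graded commutative $K$-algebra $R$, with elements $z,z'\in R_1$, such that $R$ is finite and free over the polynomial ring $K[z,z']$. Its rank $\deg R$ is the leading coefficient of its Hilbert polynomial $P_R$. The integer translates of $P_R$ span the lattice
$$\mathcal L(R)=\mathbb Z\,P_R\oplus\mathbb Z\deg R\subset\mathbb Q[t].$$

Let $D$ be a skew field containing $K$ in its centre. Polynomial variables over $D$ are always central. Thus the Hilbert basis theorem, initial ideals and Hilbert polynomials work as over a field.

We say that a finite family $R^1,\dots,R^N$ of curve algebras is:

* *pure* if the Grothendieck group $G_0$ of coherent sheaves on $\prod_j\operatorname{Proj}R^j$ is generated by the sheaves $\mathcal O(b_1,\dots,b_N)$;
* *$D$-integral* if every finitely generated $\mathbb Z^N$-graded right module over $D\otimes_K R^1\otimes_K\dots\otimes_K R^N$ has Hilbert polynomial in $\bigotimes_j\mathcal L(R^j)$, dimensions being taken over $D$.

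A pure family is $K$-integral.

**Proposition 2.1.** *If $R^1,\dots,R^N$ is $D$-integral, there is a skew field $\Delta\supset D$, with $K$ central, such that:*

1. *there is a graded $K[z,z']$-algebra homomorphism $\varphi:R^1\to\Delta[z,z']$ whose image commutes with $D$;*
2. *the family $R^2,\dots,R^N$ is $\Delta$-integral.*

*Proof.* Put $R=R^1$ and $R'=R^2\otimes\dots\otimes R^N$. Unless stated otherwise, modules are finitely generated graded right $D\otimes R$-modules, and maps have degree zero.

**Step 1: an additive function.** For a module $M$, the hypothesis applied to $M\otimes R'$ shows that $P_M\in\mathcal L(R)$. So
$$P_M(t)=r(M)\,P_R(t-1)-\rho(M)\deg R$$
with integers $r(M),\rho(M)$ that are additive in exact sequences. Call $M$

* *nonnegative* if all its submodules have $\rho\ge0$;
* *null* if it is nonnegative and $\rho(M)=0$;
* a *point* if $\rho(M)=1$ and all its nonzero submodules have $\rho\ge1$.

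Submodules and extensions of nonnegative modules are nonnegative.

Let $L=(D\otimes R)(-2)$, with generator $\omega$. It is free over $D[z,z']$, so a nonzero submodule $M$ has $r(M)\ge1$. Since $P_M\le P_L$ for large $t$, we get $r(M)=1$ and $\rho(M)\ge\rho(L)=1$. So $L$ is a point. In the same way, $L(1)$ is null.

Let $I$ be a submodule of a nonnegative module. Among the submodules containing $I$, consider those with minimal $\rho$. They are closed under sums, because $\rho(A+B)+\rho(A\cap B)=\rho(A)+\rho(B)$. So there is a largest one, denoted $\overline I$. For a map $\psi$ between nonnegative modules,
$$\psi(I)\subset I'\quad\Longrightarrow\quad\psi(\overline I)\subset\overline{I'}.\tag{2.1}$$
Indeed, $B=\overline I\cap\psi^{-1}(\overline{I'})$ contains $I$, so $\rho(\overline I/B)\le0$. Since $\overline I/B\cong(\psi(\overline I)+\overline{I'})/\overline{I'}$, maximality of $\overline{I'}$ gives (2.1).

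We need three facts.

(a) *A map from a null module to a point is zero.* Its image has $\rho\le0$.

(b) *A nonzero map between points is injective and has null cokernel.* Its image has $\rho\ge1$, so its kernel has $\rho\le0$ and vanishes. The image then has $\rho=1$, and every submodule containing it has $\rho\ge1$.

(c) *Suppose $M\subset M'$ has null quotient and $P$ is a point. Any map $M\to P$ extends to a map $M'\to P'$, for some point $P'\supset P$.* The pushout $Q$ is an extension of $M'/M$ by $P$, so it is nonnegative with $\rho(Q)=1$. The submodule $\overline 0\subset Q$ has $\rho=0$, and its image in $M'/M$ has $\rho\ge0$. Hence $\overline0\cap P=0$. By maximality of $\overline 0$, the module $P'=Q/\overline0$ is a point.

**Step 2: the skew field.** Consider the nonzero maps from $L$ to points, up to isomorphism, ordered by factorization. By (a) and (b), factorizations are unique and injective. By (c), the system is directed. Let $\Omega$ be its direct limit. It is a union of points containing $L$, and need not be finitely generated. By (a) and (c),
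$$\operatorname{Hom}(M',\Omega)\xrightarrow{\ \sim\ }\operatorname{Hom}(M,\Omega)\quad\text{whenever }M'/M\text{ is null}.\tag{2.2}$$

Put $\Delta=\operatorname{End}(\Omega)$. By (b) and (2.2), restriction identifies $\Delta$ with $\operatorname{Hom}(P,\Omega)$ for every point $P$ of the system, including $L$.

Let $0\ne\delta\in\Delta$. Then $\delta$ embeds $L$ in some $P$ with null cokernel. The inverse map $\delta(L)\to L$ extends to $P$, and then to some $\delta'\in\Delta$. We have $\delta'\delta=1$ on $L$, hence on $\Omega$. So $\Delta$ is a skew field, and $K$ is central in it. It contains $D=\operatorname{End}(L)$, with $a\omega=\omega a$ for $a\in D$.

**Step 3: proof of (1).** Let $T=K[z,z']$. The monomials of degree $i$ give an exact sequence
$$0\to T(-i)\to T^{i+1}\to T(1)^i$$
whose last map has cokernel of finite length. Tensor it over $T$ with $L$. The cokernel of $L(-i)\to L^{i+1}$ has finite colength in $L(1)^i$, so it is null. By (2.2), the elements $\omega z^jz'^{\,i-j}$, $0\le j\le i$, form a left $\Delta$-basis of $\Omega_{i+2}$.

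Let $\Delta[z,z']$ act on the left of $\Omega$, with $z,z'$ acting through $R$. This action commutes with that of $D\otimes R$. We have shown that $\Omega_{\ge2}$ is free over $\Delta[z,z']$ with basis $\omega$. Define $\varphi$ by $\omega f=\varphi(f)\omega$ for $f\in R$. Then
$$\omega ff'=\varphi(f)\omega f'=\varphi(f)\varphi(f')\omega,$$
so $\varphi$ is a homomorphism. For $a\in D$,
$$a\varphi(f)\omega=\omega af=\omega fa=\varphi(f)a\omega .$$
This proves (1).

**Step 4: ranks.** Let $\theta$ be a $q\times p$ matrix over $\Delta$, of rank $r$. Suppose its entries map $L$ into a point $P$ of the system. Put $I=\theta(L^p)\subset P^q$. We claim that
$$\rho(\overline I)=r.\tag{2.3}$$
By (b), any finitely generated $M$ with $L^s\subset M\subset\Omega^s$ has $\rho(M)\ge s$.

Row reduction gives an $r\times q$ matrix $\psi$ such that $\psi\theta$ has an $r\times r$ identity submatrix. Then $\psi(\overline I)\supset L^r$. Since $P^q$ is nonnegative, $\rho(\overline I)\ge\rho(\psi(\overline I))\ge r$.

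Row reduction also gives a $(q-r)\times q$ matrix $\psi'$ that satisfies $\psi'\theta=0$ and has an identity submatrix of size $q-r$. Then $\rho(\psi'(P^q))\ge q-r$. So the kernel of $\psi'$ on $P^q$ contains $I$ and has $\rho\le r$. This proves (2.3).

**Step 5: proof of (2).** Let $G$ be a finitely generated multigraded right $\Delta\otimes R'$-module. Write it as the cokernel of
$$\theta:\Delta\otimes E'\to\Delta\otimes E,$$
with $E,E'$ finitely generated free multigraded $R'$-modules. Choose a point $P$ into which the finitely many coefficients of $\theta$ map $L$. Then $\theta$ defines a map $L\otimes E'\to P\otimes E$. Let $I_b\subset P\otimes E_b$ be its image in multidegree $b\in\mathbb Z^{N-1}$.

By (2.1), $\bigoplus_b\overline{I_b}$ is stable under $R'$. Therefore
$$M=\bigoplus_bM_b,\qquad M_b=(P\otimes E_b)/\overline{I_b},$$
is a finitely generated multigraded $D\otimes R\otimes R'$-module. By (2.3), $\dim_\Delta G_b=\rho(M_b)$.

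By hypothesis, the Hilbert polynomial of $M$ is $A(b)P_R(t-1)-B(b)\deg R$, with $A,B\in\bigotimes_{j\ge2}\mathcal L(R^j)$. So $\dim_\Delta G_b=B(b)$ for $b\gg0$. ∎

## 3. Extracting roots

This section is entirely commutative. Fix $e\ge2$. Fields are infinite, of characteristic zero or greater than $e$.

We use three standard properties of $G_0$ [Qu, §7]:

* pullback along an affine space bundle is an isomorphism;
* $G_0(Y\times\mathbb P^1)$ is generated by twists of pullbacks from $Y$;
* restriction to the generic fibre of a morphism to an integral variety is surjective.

**Lemma 3.1.** *Fix a pure family over $K$, possibly empty. Let $\Lambda\subset(K[z,z']_e)^N$ be a linear subspace. Suppose that for all nonzero $v_1,\dots,v_N\in\overline K^2$ the map*
$$\Lambda\otimes\overline K\to\overline K^N,\qquad(g_j)\mapsto(g_j(v_j))\tag{3.1}$$
*is surjective. Let $(g_j)$ be the generic point of $\Lambda$, with field $K'=K(\Lambda)$. Then the $g_j$ are squarefree, and adding the algebras $K'[z,z',w]/(w^e-g_j)$ to the family gives a pure family over $K'$.*

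*Proof.* Let $Y$ be the product of the given curves. The surface $E=\mathbb P^2\setminus\{z=z'=0\}$ is a line bundle over $\mathbb P^1$. Define $\mathcal X\subset\Lambda\times E^N$ by the equations $w_j^e=g_j(z_j,z_j')$. By (3.1), it is an affine space bundle over $E^N$.

So $G_0(Y\times\mathcal X)$ is generated by the sheaves $\mathcal O(b)$. The same holds for the generic fibre over $\Lambda$, which is the product of all the curves.

Each projection of $\Lambda$ contains two forms $g,g'$ with no common zero. The map $g/g'$ has degree $e$ and is separable, so a general member of their pencil is squarefree. ∎

A standard graded algebra $R$ is *quadratic* if the kernel of $\operatorname{Sym}R_1\to R$ is generated by quadrics. The next lemma lets us take roots of different degrees in succession.

**Lemma 3.2.** *Suppose one member of a pure family over $K$ is $R=K[z,z',w]/(w^e-g)$, with $g$ squarefree. Over some extension $K'$ of $K$, this member can be replaced by a quadratic curve algebra containing a linear form $w$ with $w^e=g(z,z')$, so that the family remains pure.*

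*Proof.* After a linear change of $z,z'$, write $g=\gamma^e\prod_{i=1}^e(z-\theta_iz')$ over a finite Galois extension $K_1/K$ containing $\mu_e$. Put
$$B=K_1[z,z',\zeta_1,\dots,\zeta_e]\big/\big(\zeta_i^e-(z-\theta_iz')\big)_i,\qquad\deg\zeta_i=1/e,\qquad w=\gamma\zeta_1\cdots\zeta_e .$$
Let $\tilde R$ be the part of $B$ of integral degree. The ring $B$ is a quotient of $K_1[\zeta]$ by linear relations among the $\zeta_i^e$. So $\tilde R$ is a quotient of a Veronese ring by linear forms, and is quadratic. It is free over $K_1[z,z']$, with basis the monomials $\zeta^a$ such that $0\le a_i<e$ and $e\mid\sum a_i$.

Consider the automorphisms of $B$ that act on $K_1$ through $\operatorname{Gal}(K_1/K)$, fix $z,z',w$, and permute the $\zeta_i$ up to factors in $\mu_e$. They induce a finite group $\Gamma$ of automorphisms of $\tilde R$. This group surjects onto $\operatorname{Gal}(K_1/K)$, with kernel
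$$\Gamma_0=\{\epsilon\in\mu_e^e:\textstyle\prod\epsilon_i=1\}/\mu_e .$$
The monomial basis shows that $\tilde R^{\Gamma_0}=R\otimes K_1$. Hence $\tilde R^\Gamma=R$.

At most one $\zeta_i$ vanishes at any geometric point of $\tilde C=\operatorname{Proj}\tilde R$. If $\epsilon$ fixes such a point, then $e-1$ of its entries agree, and so all of them do. Thus $\Gamma_0$ acts freely, and $\tilde C\to C=\operatorname{Proj}R$ is a $\Gamma$-torsor.

Let $V$ be a faithful representation of $\Gamma$ over $K$. With the diagonal actions, put
$$K'=K_1(V)^\Gamma,\qquad R'=\big(\tilde R\otimes_{K_1}K_1(V)\big)^\Gamma .$$
By Galois descent, $R'$ is a quadratic curve algebra over $K'$ containing $z,z',w$.

The quotient $\mathcal V=(\tilde C\times_KV)/\Gamma$ is a vector bundle over $C$. Its generic fibre over $V_{K_1}/\Gamma$ is $\operatorname{Proj}R'$. If $Y$ is the product of the other curves, both maps
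$$G_0(Y\times C)\to G_0(Y\times\mathcal V)\to G_0(Y_{K'}\times_{K'}\operatorname{Proj}R')$$
are surjective and preserve the sheaves $\mathcal O(b)$. ∎

A *tower* over $K$ is an algebra $A=A^N$ obtained by setting
$$A^0=K[x_1,\dots,x_n],\qquad A^j=A^{j-1}\otimes_{K[z,z']}R^j .$$
Here $R^1,\dots,R^N$ is a pure family of quadratic curve algebras, and at step $j$ the elements $z,z'$ map to linear forms of $A^{j-1}$. A tower is quadratic, and is finite and free over $K[x]$.

**Proposition 3.3.** *Let $A$ be a tower over $K$. Let $W\subset A_e$ be a subspace with no common zero on $\operatorname{Proj}A$, and let $Z\subset\operatorname{Proj}A$ be a finite closed set. Over some extension $K'$, the tower extends to a tower $A'$ containing a linear form $y$ such that $y^e\in W\otimes K'$ and $y$ vanishes nowhere above $Z$.*

*Proof.* Let $V=A_1$, and let $\tilde W\subset\operatorname{Sym}^eV$ be the preimage of $W$. Since $A$ is quadratic and $e\ge2$, the only common zero of $\tilde W$ in $V^*$ is $0$, over any extension field.

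*Choice of pairs.* There are pairs $(\ell_j,\ell_j')\in V^2$, $1\le j\le N$, with the following properties.

(i) The $\ell_j^e$ span $\operatorname{Sym}^eV$.

(ii) Let $\phi$ be a linear functional on $\operatorname{Sym}^eV$ with values in an algebraically closed extension of $K$. Suppose that for each $j$ the functional $g\mapsto\phi(g(\ell_j,\ell_j'))$ on binary forms is evaluation at a vector. Then $\phi$ is evaluation at a vector of $V^*$.

To see this, first suppose the condition in (ii) holds for every $K$-rational pair. It is a closed condition on $\phi$ and the pair, so it holds for every geometric pair. If $\phi\ne0$, choose $\ell_0$ with $\phi(\ell_0^e)=1$, and put $p(\ell)=\phi(\ell_0^{e-1}\ell)$. The condition for $(\ell_0,\ell)$ gives $\phi(\ell^e)=p(\ell)^e$. Since $e$-th powers span $\operatorname{Sym}^eV$, the functional $\phi$ is evaluation at $p$. By Noetherianity, finitely many pairs suffice. We add more pairs to get (i).

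*The curves.* Apply Lemma 3.1 to add the curves
$$w^e=\alpha_jz^e+\beta_jz'^{\,e},\qquad 2\le j\le N,\tag{3.2}$$
over the rational function field $K_1=K(\alpha,\beta)$. Put $\beta_1=1$ and $\kappa_j=\beta_j\prod_{i>j}\alpha_i$. Over $K_1$, define
$$\pi(g_1,\dots,g_N)=\sum_j\kappa_j\,g_j(\ell_j,\ell_j'),\qquad\Lambda=\pi^{-1}(\tilde W).$$
By (i), $\pi$ maps onto $\operatorname{Sym}^eV$.

We check that (3.1) is surjective. Suppose $\sum b_jg_j(v_j)$ vanishes on $\Lambda$, with all $v_j\ne0$. This functional equals $\phi\circ\pi$ for some $\phi$ vanishing on $\tilde W$. On the $j$-th pair, $\phi$ is evaluation at $(b_j/\kappa_j)^{1/e}v_j$. By (ii), $\phi$ is evaluation at a common zero of $\tilde W$. Hence $\phi=0$, and all $b_j$ vanish.

So Lemma 3.1 lets us add the curves $w^e=g_j$, with $(g_j)$ the generic point of $\Lambda$. Apply Lemma 3.2 to each of the $2N-1$ new curves. We obtain a pure family of quadratic curve algebras over a field $K'$.

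*The tower.* Attach the algebra belonging to $g_j$ along $(\ell_j,\ell_j')$. This gives linear forms $w_j$ with $w_j^e=g_j(\ell_j,\ell_j')$. Put $u_1=w_1$. For $j=2,\dots,N$, attach the algebra belonging to (3.2) along $(u_{j-1},w_j)$. This gives $u_j$ with $u_j^e=\alpha_ju_{j-1}^e+\beta_jw_j^e$.

Then $y=u_N$ satisfies $y^e=\pi(g_1,\dots,g_N)$. Since $\Lambda\to W\otimes K_1$ is surjective, this is a generic element of $W$. It therefore vanishes nowhere above $Z$. ∎

## 4. Proof of Theorem B

Field extensions preserve Hilbert functions and Betti numbers. We take $K$ infinite and enlarge it freely.

**Step 1: a triangular system.** We construct a tower $A$ and linear forms $y_1,\dots,y_n\in A_1$, with no common zero on $\operatorname{Proj}A$, such that
$$y_i^{a_i}\in(f_1,\dots,f_i,y_{i+1},\dots,y_n)\qquad(1\le i\le c).\tag{4.1}$$
Start with $A=K[x]$ and linear forms $y_{c+1},\dots,y_n$ completing the $f_i$ to a system of parameters.

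We proceed by descending induction on $i$. Suppose $f_1,\dots,f_i,y_{i+1},\dots,y_n$ have no common zero. Their degrees are at most $a_i$, so the degree $a_i$ part $W$ of their ideal has no common zero. The set
$$Z=V(f_1,\dots,f_{i-1},y_{i+1},\dots,y_n)$$
misses the hypersurface $f_i=0$, so it is finite. Proposition 3.3 gives $y_i$ satisfying (4.1), such that $f_1,\dots,f_{i-1},y_i,\dots,y_n$ have no common zero.

**Step 2: a homomorphism $A\to\Delta[x]$.** Apply Proposition 2.1 successively to the curve algebras $R^j$ of the tower. We get skew fields $K=\Delta_0\subset\dots\subset\Delta_N=\Delta$ and homomorphisms $\varphi_j:R^j\to\Delta_j[z,z']$ whose coefficients commute with $\Delta_{j-1}$.

Suppose we have a graded $K[x]$-algebra homomorphism $A^{j-1}\to\Delta_{j-1}[x]$. In $\varphi_j$, substitute for $z,z'$ the images of the two attaching forms. These commute with each other and with the coefficients of $\varphi_j$. We obtain a homomorphism $R^j\to\Delta_j[x]$ whose image commutes with that of $A^{j-1}$. Hence we obtain $A^j\to\Delta_j[x]$.

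We keep the name $y_i$ for the image of $y_i$ in $\Delta[x]$. These linear forms commute with each other.

**Step 3: the monomials $y^\alpha$ are a left $\Delta$-basis of $\Delta[x]$.** Make $\Delta[x]$ a left module over $\Delta[Y_1,\dots,Y_n]$ by
$$(\delta Y^\alpha)\cdot f=\delta f y^\alpha .$$
Since $A$ is finite over $K[y]$, so is its subalgebra $K[y,x]$. Hence finitely many monomials $x^\beta$ generate $\Delta[x]$ over $\Delta[Y]$.

Suppose a nonzero homogeneous $p\in\Delta[Y]$ kills $1$. It then kills every $x^\beta$, because these are central. So $\Delta[x]$ is a quotient of a finite sum of shifts of $\Delta[Y]/\Delta[Y]p$. This forces $\dim_\Delta\Delta[x]_t=O(t^{n-2})$, which is false.

Thus the map $\Delta[Y]\to\Delta[x]$, $p\mapsto p\cdot1$, is injective. Comparing dimensions in each degree shows that it is bijective.

**Step 4: degeneration.** Under this bijection, the two-sided ideal $\Delta\otimes I$ corresponds to a homogeneous left ideal $\mathfrak a\subset\Delta[Y]$ with the Hilbert function of $I$.

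Tensor a minimal free resolution of $I$ with $\Delta$. The differentials have central entries, so they are $\Delta[Y]$-linear. By Step 3, we get a minimal free resolution of $\mathfrak a$. So $\mathfrak a$ has the Betti numbers of $I$.

By (4.1), $\mathfrak a$ contains an element $Y_i^{a_i}+\sum_{j>i}p_jY_j$ of degree $a_i$. Its reverse lexicographic leading monomial is $Y_i^{a_i}$. The leading monomials of $\mathfrak a$ therefore span a monomial ideal $M\subset K[Y]$ that contains all $Y_i^{a_i}$ and has the Hilbert function of $I$.

Filter the Koszul complex of $\Delta[Y]/\mathfrak a$ by the monomial order. The associated graded complex is the Koszul complex of $\Delta\otimes K[Y]/M$. So the Betti numbers of $M$ are at least those of $I$.

For ideals containing the pure powers $Y_i^{a_i}$, Theorem B is known over every field. The Hilbert function statement is due to Clements and Lindström [CL], and the Betti number statement to Mermin and Murai [MM]. Applying these results to $M$ finishes the proof. ∎

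## 5. The tangent space of a Hodge locus

Return to the setting of Theorem A, and put
$$m=k+1,\qquad e=d-1,\qquad\sigma=m(d-2),\qquad[a]=1+t+\dots+t^{a-1}.$$
The hypothesis $d\ge2+2/k$ says that $d\le\sigma$.

Counting monomials shows that $c_1$ is the coefficient of $t^d$ in $[e]^m$. For $d\ge4$, it shows that $c_2$ is the coefficient of $t^d$ in
$$[e]^{m-1}[e-1][2]=[e]^m+t\,[e]^{m-1}[e-2].\tag{5.1}$$
In particular $c_2>c_1$ when $4\le d<\sigma$.

A *functional of degree $\tau$* is a linear form $\mu$ on $S_\tau$. For $P\in S_a$, let $P\mu$ be the functional $Q\mapsto\mu(PQ)$, of degree $\tau-a$. If $\mu\ne0$, then $S/\operatorname{Ann}\mu$ is Artinian Gorenstein of socle degree $\tau$. Its Hilbert function $h_\mu(j)=\dim S_j\mu$ satisfies $h_\mu(j)=h_\mu(\tau-j)$.

**Lemma 5.1.** *Let $\mu\ne0$ be a functional of degree $\tau$, killed by the Jacobian ideal $J_F$ of some $F\in U$.*

1. *If $\tau=m(e-1)+s$ with $0\le s\le e-1$, then $\sum_j h_\mu(j)t^j\ge[e]^m[s+1]$ coefficientwise.*
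2. *If $\tau=\sigma>d$ and $h_\mu(d)=c_1$, then $h_\mu(1)=m$.*
3. *If $\tau=\sigma>d\ge4$ and $h_\mu(1)>m$, then $h_\mu(d)\ge c_2$. If equality holds, then $h_\mu(j)$ is the coefficient of $t^j$ in (5.1) for all $j\le\sigma-d$.*

*Proof.* The ideal $J_F$ is generated by a regular sequence of $2m$ forms of degree $e$. Apply Theorem B to $\operatorname{Ann}\mu$, and number the variables backwards. Then $h_\mu$ counts a set $\mathcal O$ of exponent vectors in $[0,e-1]^{2m}$ that is closed under division. In each degree, $\mathcal O$ is an initial segment for the order that compares the last differing exponent.

The first vector of degree $\tau$ is $(e-1,\dots,e-1,s,0,\dots,0)$, with $m$ entries $e-1$ before $s$. Counting its divisors gives (1).

Now let $\tau=\sigma$. Then $\mathcal O$ contains the set $\mathcal O^1$ of divisors of $(x_1\cdots x_m)^{e-1}$, which has $m$ elements of degree $\sigma-1$.

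If $d\ge4$ and $h_\mu(\sigma-1)=h_\mu(1)>m$, then $\mathcal O$ also contains the next monomial of degree $\sigma-1$. This is $(x_1\cdots x_{m-1})^{e-1}x_m^{e-3}x_{m+1}$. Its divisors, together with $\mathcal O^1$, form a set $\mathcal O^2$ with generating function (5.1). Hence $h_\mu(d)\ge c_2$.

For $i=1,2$, the monomials outside $\mathcal O^i$ span an ideal generated in degrees at most $d$. So if $\mathcal O\supset\mathcal O^i$ with equality in degree $d$, equality holds in all degrees at least $d$. The remaining assertions follow from the symmetry of $h_\mu$. ∎

Let $\eta=\sum_i(-1)^ix_i\,dx_1\wedge\dots\widehat{dx_i}\dots\wedge dx_{2m}$. For $j\ge-1$, define a functional of degree $\sigma+jd$, depending holomorphically on $F$, by
$$\lambda_j(P)=\Big\langle\lambda,\ \operatorname{Res}\frac{P\eta}{F^{m+j}}\Big\rangle .$$
By Griffiths [Gf], for $j=-1,0$ these residues span step $k-j$ of the Hodge filtration on primitive cohomology. So $V_\lambda$ is defined by $\lambda_{-1}=0$. On $V_\lambda$, the functional $\lambda_0$ is nonzero and determines $\lambda$.

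Write $\partial_v$ for the derivative along $v\in\mathbb C^{2m}$. Write $\nabla_G$ for the derivative with respect to $F$ in the direction $G\in S_d$. Cancelling $F$, discarding an exact form, and differentiating the periods give, respectively,
$$F\lambda_{j+1}=\lambda_j,\qquad(m+j)\lambda_{j+1}(P\,\partial_vF)=\lambda_j(\partial_vP),\qquad\nabla_G\lambda_j=-(m+j)\,G\lambda_{j+1}.\tag{5.2}$$

For $F\in V_\lambda$, put $I=\operatorname{Ann}\lambda_0$ and $h=h_{\lambda_0}$. This is the Gorenstein ideal used by Voisin and Otwinowska. With $j=-1$, (5.2) shows that $J_F\subset I$ and that the Zariski tangent space of $V_\lambda$ is $I_d$. With $j=0$, it gives
$$m\,(\partial_vF)\,q\lambda_1=(\partial_vq)\,\lambda_0\qquad\text{for homogeneous }q\in I.\tag{5.3}$$

Lemma 5.1(1) gives $h(1)\ge m$ and $h(d)\ge c_1$. **This proves Theorem A(1).**

We also need the following well-known description of complete intersection classes.

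**Lemma 5.2.** *Let $F=\sum_{i=1}^mq_iG_i\in U$, with $q_1,\dots,q_k$ linear and $\deg q_m=a\in\{1,2\}$. If $a=2$, assume $d\ge4$. Put $Z=V(q_1,\dots,q_m)$ and $\mathfrak c=(q_1,\dots,q_m,G_1,\dots,G_m)$.*

*The Hodge locus of $[Z]_{\rm prim}$ is smooth of codimension $c_a$ at $F$, and is obtained locally by varying the $q_i$ and $G_i$. In particular, $\Sigma_a$ is irreducible of codimension $c_a$. Any primitive Hodge class whose ideal contains $\mathfrak c_d$ is a rational multiple of $[Z]_{\rm prim}$.*

*Proof.* By the Lefschetz hyperplane theorem, $X_F$ has an integral $2k$-dimensional homology class of degree $1$. If $[Z]_{\rm prim}=0$, pairing $[Z]$ with this class gives $a/d\in\mathbb Z$, which is false.

Since $X_F$ is smooth, the generators of $\mathfrak c$ have no common zero. So $\mathfrak c$ is a complete intersection of socle degree $\sigma$, and $\mathfrak c_d$ has codimension $c_a$. Since $d\le\sigma$, a Gorenstein ideal of socle degree $\sigma$ containing $\mathfrak c_d$ contains $\mathfrak c$, and hence equals it.

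The map $(q_i,G_i)\mapsto\sum q_iG_i$ lands locally in the Hodge locus of $[Z]_{\rm prim}$, and its differential has image $\mathfrak c_d$. So the ideal of $[Z]_{\rm prim}$ is $\mathfrak c$, and the differential maps onto the Zariski tangent space. This gives the assertions about the locus. The last assertion holds because $\operatorname{Ann}\lambda_0$ determines $\lambda_0$ up to a scalar. ∎

## 6. The two largest components

Tangent spaces alone do not identify the components: the fake linear cycles of [DV] also have $h(d)=c_1$. We therefore apply Lemma 5.1 a second time, now to $\lambda_1$.

Assume $d<\sigma$. Replace $H$ by a small open subset of its smooth locus on which $h$ is constant. Then the spaces $I_a$ form holomorphic vector bundles on $H$. Write
$$\operatorname{codim}H=h(d)+\varepsilon,$$
so that $\varepsilon$ is the codimension of $T_FH$ in $I_d$.

**Lemma 6.1.** *Let $q\in I_a$ and $q'\in I_b$, with $a,b\le2$. Then $\mu=qq'\lambda_1$ is killed by $J_F$, and*
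$$h_\mu(d-b)\le h(a)+\varepsilon .$$

*Proof.* For the first assertion, multiply (5.3) by $q'$.

Extend $q$ to a local holomorphic section of $I_a$. Differentiating $q\lambda_0=0$ along $G\in T_FH$ gives
$$(\nabla_Gq)\,\lambda_0=m\,Gq\lambda_1.\tag{6.1}$$
The forms $R\in S_{d-b}$ with $q'R\in T_FH$ make up a subspace of codimension at most $\varepsilon$. For these, (6.1) shows that $R\mu\in S_a\lambda_0$. ∎

### 6.1. The linear case

**Proposition 6.2.** *Suppose $h(1)=m$. Suppose also that $\operatorname{codim}H=c_1$, or that $d\ge4$ and $\operatorname{codim}H\le c_2$. Then $\lambda$ is a rational multiple of the primitive class of a $k$-plane, and $\operatorname{codim}H=c_1$.*

*Proof.* We first show that $zz'\lambda_1=0$ for all $z,z'\in I_1$. The functional $\mu=zz'\lambda_1$ has degree $(m+1)(e-1)$. If it is nonzero, Lemma 5.1(1) gives
$$h_\mu(e)\ge\binom{m+e}{e}-(m+1)\ge\binom{k+e}{k}.\tag{6.2}$$
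On the other hand, either $\varepsilon=0$ or
$$\varepsilon\le c_2-c_1=\binom{k+e}{k}-\binom{m+2}{2}+2 .$$
In both cases $m+\varepsilon<\binom{k+e}{k}$. This contradicts Lemma 6.1.

Let $\Pi=V(I_1)$, which is a $k$-plane. Fix $0\ne z\in I_1$ and put $\nu=z\lambda_1$. This functional has degree $\sigma+e$ and is killed by $I_1$. By (5.3),
$$m(\partial_vF)\,\nu=z(v)\,\lambda_0 .$$
So $\nu\ne0$, and $\nu$ is killed by the forms $\partial_vF$ with $z(v)=0$.

These forms must have a common zero $p\in\Pi$. Otherwise $\operatorname{Ann}\nu$ would contain a complete intersection of $m$ linear forms and $m$ forms of degree $e$, whose socle degree is only $\sigma$.

At $p$, the differential $dF$ is a multiple of $z$, and it is nonzero because $X_F$ is smooth. Since $z(p)=0$, Euler's formula gives $F(p)=0$.

Thus the image of $\Pi\cap X_F$ under the Gauss map contains the $k$-dimensional space $\mathbb P(I_1)$. It follows that $\dim(\Pi\cap X_F)\ge k$, so $\Pi\subset X_F$.

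Write $F=\sum z_iG_i$, where the $z_i$ form a basis of $I_1$. Then $G_i\in J_F+(I_1)\subset I$, and Lemma 5.2 applies. ∎

If $\operatorname{codim}H=c_1$, then $h(d)=c_1$, so $h(1)=m$ by Lemma 5.1(2). Proposition 6.2 and Lemma 5.2 **prove Theorem A(2).**

Now let $d\ge4$ and $c_1<\operatorname{codim}H\le c_2$. By Proposition 6.2, $h(1)>m$. Lemma 5.1(3) then gives
$$h(d)=\operatorname{codim}H=c_2,\qquad\varepsilon=0.\tag{6.3}$$
**This proves Theorem A(3).**

### 6.2. The quadric case

Assume the hypotheses of Theorem A(4). Then (6.3) holds and $\sigma-d\ge2$. By Lemma 5.1(3),
$$h(1)=m+1,\qquad h(2)=\binom{m+2}{2}-1 .$$
So in suitable coordinates $z_1,\dots,z_k,w_0,\dots,w_m$, the ideal generated by $I_1$ and $I_2$ is
$$\mathfrak q=(z_1,\dots,z_k,q),\qquad0\ne q\in\mathbb C[w]_2 .$$

**Step 1: $\mathfrak q^2\lambda_1=0$ at every point of $H$.** For a product of two linear generators, this follows from (6.2) and Lemma 6.1, because $\binom{k+e}{k}>m+1$.

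Let $\mu$ be $z_iq\lambda_1$ or $q^2\lambda_1$. Its degree is $m(e-1)+s$, with $s=e-2$ or $s=e-3$. If $\mu\ne0$, then Lemma 5.1(1) and $e\ge4$ give
$$h_\mu(d-2)\ge\binom{m+e-1}{m}-(m+1)\ge\binom{m+3}{3}-(m+1)>h(2)\ge h(1).$$
This again contradicts Lemma 6.1.

**Step 2: near $F$, the manifold $H$ contains $F+\mathfrak q_d$.** Shrink $H$ so that the holomorphic map $\Psi:F\mapsto(I_1,I_2)$, with values in a product of Grassmannians, has constant rank.

We have $\mathfrak q_d\subset I_d=T_FH$. By Step 1 and (6.1), $d\Psi$ vanishes on $\mathfrak q_d$. Along a fibre of $\Psi$ the ideal $\mathfrak q$ is constant, so the constant vector fields in $\mathfrak q_d$ are tangent to that fibre. Hence the fibre through $F$ contains a neighbourhood of $F$ in $F+\mathfrak q_d$.

**Step 3: the shape of $F$.** Write
$$F\equiv F_0(w)+\sum_{i=1}^kz_iF_i(w)\pmod{(z)^2}.$$
We claim that either $q$ divides $F_0$, or there are linear forms $u,\ell$ with
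$$\mathfrak q=(z_1,\dots,z_k,u^2),\qquad F\in u\ell^{e}+\mathfrak q_d.\tag{6.4}$$

The claim concerns only $q$ and $F_0$. By Step 2, we may therefore take $F_1,\dots,F_k$ general. We use the following fact for finitely many pairs depending only on $q$ and $F_0$.

> $(*)$ If $g,g'\in\mathbb C[w]$ are coprime forms of positive degree and the $F_i$ are general, then $(z_1,\dots,z_k,F_1,\dots,F_k,g,g')$ is a complete intersection of socle degree $\sigma-d+\deg g+\deg g'$.

Put $\nu=q\lambda_1$, of degree $\sigma+d-2$. By (5.3),
$$m(\partial_vF)\,\nu=(\partial_vq)\,\lambda_0.\tag{6.5}$$
No nonzero linear form in $w$ lies in $I$, so $\nu\ne0$. By Step 1, $\mathfrak q$ kills $\nu$. By (6.5), so does each $F_i$ with $i\ge1$. So does $F_0$, because $F\nu=q\lambda_0=0$.

Suppose $q\nmid F_0$. Since $\sigma+d-2>\sigma+2$, the fact $(*)$ shows that $q$ and $F_0$ are not coprime. So
$$q=uu',\qquad F_0=uG,\qquad u'\nmid G,$$
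with $u,u'$ linear.

The functional $u\nu$ has degree greater than $\sigma$ and is killed by $u'$ and $G$. By $(*)$, it is zero. Then (6.5) gives $u\,\partial_vq\in I$ for all $v$. Since $u$ is a directional derivative of $q$, we get $u^2\in I_2$. So we may take $u'=u$ and $q=u^2$.

Let $\overline G\ne0$ be the restriction of $G$ to $u=0$. The functional $u\lambda_0$ is nonzero, has degree $\sigma-1$, and is killed by $u$, the $z_i$ and $F_1,\dots,F_k$. It is also killed by $\partial_vG$ whenever $u(v)=0$ and all $z_i(v)=0$, because then $u\,\partial_vG=\partial_vF_0\in I$.

Choose such a $v$ with $\partial_v\overline G\ne0$. By $(*)$,
$$\operatorname{Ann}(u\lambda_0)=(z_1,\dots,z_k,F_1,\dots,F_k,u,\partial_vG),$$
since both ideals are Gorenstein of socle degree $\sigma-1$. Modulo $(z,u)$, this ideal is one-dimensional in degree $e-1$. So all first derivatives of $\overline G$ are proportional, and $\overline G=\ell^e$ for a linear form $\ell$. This is (6.4).

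**Step 4: the forms (6.4) are too few.** We count parameters.

* The $k$-plane $V(z,u)$ depends on $m^2$ parameters.
* The $(k+1)$-plane $V(z)$ containing it depends on $m-1$ more.
* The restriction of $\ell$ to the $k$-plane depends on $m$ more.

The space $\mathfrak q_d$ has codimension $\binom{k+d}{k}+\binom{k+e}{k}$. So the forms (6.4) lie in a subvariety of codimension at least
$$c_1+\binom{k+e}{k}-2m+1=c_2+\binom m2>c_2 .$$

Hence $F\in\mathfrak q$ on a dense open subset of $H$, and this subset lies in $\Sigma_2$. By Lemma 5.2, $\Sigma_2$ is irreducible of codimension $c_2$. So it is the Zariski closure of $H$.

Finally, take a point $F$ of this subset at which $\Sigma_2$ is smooth. In the notation of Lemma 5.2,
$$I_d=T_FH=T_F\Sigma_2\supset\mathfrak c_d .$$
So $\lambda$ is a rational multiple of the primitive class of the quadric $V(\mathfrak q)$. **This proves Theorem A(4).** ∎

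**Remaining cases.** We do not determine the second largest component for cubics, or prove its uniqueness for quartics. Theorem B is not proved in characteristic $0<p\le a_c$.
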